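\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\cI}{\mathcal I}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title{Proof of Aldous's conjecture and of a Brownian limit\\ for random Eulerian circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the uniform random Eulerian circuit of the bidirected torus $(\Z/N\Z)^d$ in every dimension $d\geq3$. We prove Aldous's conjecture that each excursion from the origin has length either of order $1$ or of order $N^d$, and show that the long excursions divide the circuit like independent uniform points on a circle. We also prove that the finite-dimensional distributions of the circuit converge to those of Brownian motion at every scale up to the size of the torus, with exactly the diffusion constant of simple random walk. The proof compares the circuit, at a small cost in entropy, with a model solved by the BEST theorem. The cost is controlled by the one-endedness of the uniform spanning forest.
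\end{abstract}

\section{Introduction}

An \textbf{Eulerian circuit} of a finite digraph is a closed path that crosses each edge exactly once. Uniform Eulerian paths and circuits are the basic objects of the theory of partial exchangeability of Diaconis and Freedman \cite{DF}, since they describe a Markov chain conditioned on its transition counts. They can be sampled by combining a uniform spanning tree with the de Bruijn--Ehrenfest--Smith--Tutte (BEST) bijection \cite{BE,KMUW}. Halberstam and Hutchcroft \cite{HH} took this description to infinite volume and proved the Diaconis--Freedman conjecture, by showing that a digraph carries at most one Gibbs measure on single infinite Eulerian paths. They observed that a limit of Eulerian paths may instead break into many paths, and left this case aside.

We will see that this is what happens on the cubic lattice. Let $\T=(\Z/N\Z)^d$, with neighbours joined by one edge in each direction, so that there are $m=2dN^d$ edges. We write $e^-$ and $e^+$ for the tail and head of an edge. Let $\sigma$ be a uniform Eulerian circuit of $\T$, regarded as the cyclic permutation taking each edge to the next. The circuit consists of $2d$ \textbf{excursions} from the origin, one for each outgoing edge, with lengths $L_1,\ldots,L_{2d}$. The following conjecture goes back to 1996 and is discussed in \cite{AY}.

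\begin{conjecture}[Aldous]\label{conj}
Let $d\geq3$. As $N\to\infty$, the numbers of excursions whose length is of order $N^d$, of order $1$, and of intermediate order converge in distribution to $(S,2d-S,0)$ for some random $S\in\{1,\ldots,2d\}$.
\end{conjecture}

The conjecture is suggested by an analogy with simple random walk. The analogy is hard to justify, because the circuit may never reuse an edge and must eventually use them all. This is a lattice version of the dense polymer, for which Flory predicted Gaussian statistics in three dimensions \cite{Flory}. The BEST bijection also identifies the circuit with a stationary rotor walk, or \emph{Eulerian walker} \cite{PDDK,HLMPPW}. For rotor walks started from a spanning forest, Chan \cite{Chan1,Chan2} compared the expected numbers of visits with the Green function of simple random walk. Bou-Rabee and Peres \cite{BP} found the range exponent in the plane for the quite different case of independent initial rotors. We know of no earlier proof of Conjecture~\ref{conj}, or of a central limit theorem for the circuit, in any dimension $d\geq 3$.

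Our first theorem proves the conjecture and identifies the law of the long excursions.

\begin{theorem}\label{thm:aldous}
Let $d\geq3$. As $N\to\infty$, the pair $((L_i)_i,(L_i/m)_i)$ converges in distribution in $(\mathbb N\cup\{\infty\})^{2d}\times[0,1]^{2d}$ to a pair $((L_i^\infty)_i,(V_i)_i)$. Conditionally on $L^\infty$, the vector $(V_i:L_i^\infty=\infty)$ is uniform on the simplex of nonnegative vectors with sum $1$, and the other $V_i$ vanish. The number $S=\#\{i:L_i^\infty=\infty\}$ takes each of the values $1,\ldots,2d$ with positive probability.
\end{theorem}

\subsection{The Brownian limit}

Our second theorem justifies the analogy itself. Let $e_0$ be a uniform edge leaving the origin and let $X_n=(\sigma^ne_0)^-$. Let $B$ be Brownian motion with $\operatorname{Cov}(B_t)=(t/d)I$, which is the scaling limit of simple random walk.

\begin{theorem}\label{thm:BM}
Let $d\geq3$. The following hold in the sense of finite-dimensional distributions as $N\to\infty$.
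\begin{enumerate}
\item The process $(X_{\lfloor tN^2\rfloor}/N)_{t\geq0}$ converges to $B$ modulo $\Z^d$.
\item If $R\to\infty$ and $R/N\to0$, and $\T$ is identified with $(-N/2,N/2]^d\cap\Z^d$, then $(X_{\lfloor tR^2\rfloor}/R)_{t\geq0}$ converges to $B$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:infinite}
Let $d\geq3$. As $N\to\infty$, the path $(X_n)_{n\geq0}$ converges locally in law to an infinite path $X^\infty$ in $\Z^d$ that repeats no directed edge. The finite-dimensional distributions of $(X^\infty_{\lfloor tR^2\rfloor}/R)_{t\geq0}$ converge to those of $B$ as $R\to\infty$.
\end{corollary}

Thus the self-interaction has no effect on the limit, even in dimension three and even on the diffusion constant. We do not prove tightness in the uniform topology, and our methods do not cover $d=2$.

\subsection{About the proof}

We mark a sparse set of edges and allow the circuit to break into several cycles, each of which must contain a mark. In this relaxed model the BEST theorem gives an exact diffusion equation, with subgaussian errors, for any colouring that is refreshed at the marks. The true circuit has entropy of order one per mark relative to the relaxed model, which is too much. This entropy comes from short cycles through the marks, and we make it arbitrarily small by first revealing a short stretch of the circuit after each mark. The resulting bound excludes intermediate excursions. It also shows that, near a typical point, the pasts of the many strands of the circuit have Brownian statistics. Finally, we exchange strands to transfer these statistics to a single strand and to decouple its past from its future.

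Several ideas are borrowed. The use of one-endedness to control last-exit forests follows \cite{HH,Chan2}. The identity \eqref{eq:rotor} is a form of the rotor weights of Holroyd and Propp \cite{HP}. The entropy comparison is in the spirit of the theory of hydrodynamic limits \cite{GPV}. The exchanges are split-and-merge moves, as in \cite{Schramm,Anari}, and we use them much as surgery is used in \cite{LS}.

\section{Background}

Throughout, $d\geq3$. Constants $C,c$ depend only on $d$ and on any subscripts. Distances are in the supremum norm unless stated otherwise.

\subsection{Routings, marks, and the BEST theorem}

\noindent\textbf{Routings.} Let $H$ be a finite digraph in which each vertex $x$ has in-degree and out-degree $d_x\in\{1,\ldots,2d\}$. A \textbf{routing} is a permutation $\sigma$ of the edges with $(\sigma e)^-=e^+$ for all $e$. A \textbf{trail} is a path with no repeated edge. A \textbf{chord} is a pair of distinct edges with the same tail. Composing $\sigma$ with the transposition of a chord merges two cycles or splits one.

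Given a nonempty set $A$ of \textbf{marked} edges, let $\Omega(H,A)$ be the set of routings all of whose cycles meet $A$. When $|A|=1$ these are the Eulerian circuits. The \textbf{piece} of $a\in A$ is the trail $a,\sigma a,\ldots$ stopped just before the next mark. Put
\[
\mathcal Lu(x)=\sum_{e^-=x}\bigl(u(x)-\one_{e\notin A}u(e^+)\bigr).
\]
A \textbf{forest} is a choice of an outgoing edge $\rho_x$ at each vertex that creates no cycle of unmarked edges. By the matrix-tree theorem there are $\det\mathcal L$ forests. If $H$ is connected then $\mathcal L$ is invertible, and its inverse $G=G_{H,A}$ has nonnegative entries.

\medskip
\noindent\textbf{Stacks.} Fix an order on $A$ and traverse the pieces in this order. The \textbf{stack} at $x$ lists the edges leaving $x$ in order of use, where a marked edge counts as used at the end of the piece that arrives at it. Subdividing the marked edges and identifying their midpoints turns the usual BEST theorem \cite{BE} into the following statement.

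\begin{theorem}[BEST]\label{thm:BEST}
For each order on $A$, taking stacks is a bijection from $\Omega(H,A)$ to the families of orderings of the outgoing edges whose last entries form a forest. In particular $|\Omega(H,A)|=\det\mathcal L\prod_x(d_x-1)!$.
\end{theorem}

We will use the identity
\begin{equation}\label{eq:det}
\det\mathcal L'/\det\mathcal L=\det\bigl(I+(\mathcal L'-\mathcal L)G\bigr).
\end{equation}
If $\mathcal L'-\mathcal L$ is supported on $F\times F$, the right side is a polynomial in the entries of $G$ on $F\times F$.

\medskip
\noindent\textbf{Contraction.} Suppose we are given edge-disjoint trails in $\T$, each starting with a mark and containing no other mark. We \textbf{contract} them by replacing each trail by a single marked edge with the same endpoints and deleting the vertices left without edges. If $H$ is the resulting digraph, then $\Omega(H,A)$ is identified with the set of routings in $\Omega(\T,A)$ that follow the given trails.

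\subsection{Green functions and spanning forests}

Let $\Delta u(x)=\sum_{y\sim x}(u(x)-u(y))$. Its eigenvalues on $\T$ are $\omega(\theta)=\sum_j(2-2\cos\theta_j)$ for $\theta\in(2\pi/N)\Z^d$. Let $g$ be the mean-zero solution of $\Delta g=\delta_0-N^{-d}$. It is standard that
\begin{equation}\label{eq:g}
|g(x)|\leq C(1+|x|)^{2-d},
\end{equation}
and that $g$ converges pointwise as $N\to\infty$ to the Green function $g_\infty$ of $\Z^d$.

The one-endedness of the uniform spanning forest of $\Z^d$ \cite{Pem,BLPS} will be used in the following form.

\begin{theorem}[{Lyons--Morris--Schramm \cite{LMS}}]\label{thm:LMS}
Take the uniform spanning forest of $[-n,n]^d$ with two components, one containing the origin and the other the wired boundary. In the weak limit as $n\to\infty$, the component of the origin is almost surely finite.
\end{theorem}

\begin{lemma}\label{lem:local}
For each $n$, the joint law of the first $n$ steps of the $2d$ excursions converges as $N\to\infty$. So does the law of $(X_0,\ldots,X_n)$.
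\end{lemma}

\begin{proof}
Mark the edges leaving $0$. The excursions have the law of the pieces of a uniform element of $\Omega(\T,A)$, and the circuit joins them in an independent uniform cyclic order. The probability that they begin with given trails is $|\Omega(H,A)|/|\Omega(\T,A)|$, where $H$ is the contraction. By Theorem~\ref{thm:BEST} and \eqref{eq:det}, with identity rows at deleted vertices, this is a fixed polynomial in finitely many entries of $G_{\T,A}$. These entries converge, since $G_{\T,A}(x,0)=1/2d$ and $G_{\T,A}(x,y)=g(x-y)-g(x)-g(y)+g(0)$ for $y\neq0$.
\end{proof}

\section{Proof}

In Section~\ref{s:conc} we prove a concentration estimate for the relaxed model, and in Section~\ref{s:cost} we bound the cost of the relaxation. We exclude intermediate excursions in Section~\ref{s:medium} and compute local averages in Section~\ref{s:avg}. The local limit is studied in Section~\ref{s:strands}, and the theorems are deduced in Section~\ref{s:main}.

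\subsection{Concentration for colourings}\label{s:conc}

Let $H$ be connected and let $h:A\to\mathbb C$ satisfy $|h|\leq1$. Give each edge $e$ in the piece of $a$ the \textbf{colour} $\chi(e)=h(a)$, and put
\[
n(x)=\frac1{d_x}\sum_{e^-=x}\chi(e),\qquad \eta(e)=\chi(e)-n(e^-).
\]
Let $W$ be a set of vertices $x$ that have no marked outgoing edge and satisfy $G(x,x)\leq\Gamma$, where $\Gamma\geq1$. Write $\eta^W(e)=\eta(e)\one(e^-\in W)$.

\begin{lemma}\label{lem:conc}
Let $\nu$ be a probability measure on $\Omega(H,A)$ with relative entropy $\cH$ with respect to the uniform measure. For every real positive semidefinite matrix $Q$,
\[
\E_\nu\langle\eta^W,Q\eta^W\rangle\leq C_\Gamma\bigl(\tr Q+\|Q\|\,\cH\bigr).
\]
\end{lemma}

\begin{proof}
Constant colourings have $\eta=0$, so by linearity we may assume that $h$ takes values in $[0,1]$. We claim that under the uniform measure
\begin{equation}\label{eq:subg}
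\E e^{\langle b,\eta^W\rangle}\leq e^{C_\Gamma\|b\|^2}\qquad\text{for every real }b.
\end{equation}
By orthogonal projection we may assume that $b$ vanishes on edges with tail outside $W$ and sums to zero over the edges leaving each vertex. Then $\langle b,\eta^W\rangle=\langle b,\chi\rangle$. By Jensen's inequality and $h=\int_0^1\one(h>t)\,dt$, we may also assume that $h=\one_{A_1}$ for some $A_1\subseteq A$.

For a stack $(f_1,\ldots,f_{d_x})$ at $x$ put $w_x=d_x^{-1}\sum_i i\,b(f_i)$, and let $w=\sum_xw_x$. Moving $f_1$ to the end of the stack increases $w_x$ by $b(f_1)$. Compute $w$ using an order on $A$ in which $A_1$ comes first. Let $w'$ be its value when the block $A_1$ is moved to the end. This moves the edges of colour $1$ from the start to the end of each stack in $W$, so that
\begin{equation}\label{eq:rotor}
\langle b,\chi\rangle=w'-w.
\end{equation}
By Theorem~\ref{thm:BEST}, $w$ and $w'$ have the same law. By Cauchy--Schwarz it therefore suffices to prove \eqref{eq:subg} with $w-\E w$ in the exponent. Given the forest $\rho$, the $w_x$ are independent, have means $b(\rho_x)/2$, and are bounded by $C\max_{e^-=x}|b(e)|$. By Hoeffding's lemma it remains to treat $\sum_xb(\rho_x)$.

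Let $c_x=\log(d_x^{-1}\sum_{e^-=x}e^{b(e)})$, so that $0\leq c_x\leq\frac12\sum_{e^-=x}b(e)^2$. Let $P_b$ be the substochastic matrix in which each unmarked edge $e$ leaving $x$ has weight $e^{b(e)-c_x}/d_x$. The matrix-tree theorem gives
\[
\E e^{\sum_xb(\rho_x)}=e^{\sum_xc_x}\det(I-P_b)/\det(I-P_0).
\]
The function $-\log\det(I-P_b)=\sum_k\tr(P_b^k)/k$ is convex in the logarithms of the weights. At $b=0$ its derivative in the coordinate $e$ is $q(e)=\one_{e\notin A}G(e^+,e^-)$, and $\sum_{e^-=x}q(e)=d_xG(x,x)-1$. Hence
\[
\log\E e^{\sum_xb(\rho_x)}\leq-\langle q,b\rangle+\sum_xd_xG(x,x)c_x\leq-\langle q,b\rangle+d\,\Gamma\|b\|^2.
\]
Applying this to $tb$ with $t\to0^\pm$ shows that $-\langle q,b\rangle$ is the mean of $\sum_x b(\rho_x)$. This proves \eqref{eq:subg}.

Now let $t=1/(8C_\Gamma\|Q\|)$, and take $b=\sqrt{2tQ}\,Z$ in \eqref{eq:subg} with $Z$ a standard Gaussian vector. Averaging over $Z$ gives
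\[
\E e^{t\langle\eta^W,Q\eta^W\rangle}\leq\det(I-4C_\Gamma tQ)^{-1/2}\leq e^{4C_\Gamma t\tr Q}.
\]
The lemma follows from the entropy inequality $\E_\nu f\leq\cH+\log\E e^f$.
\end{proof}

\subsection{The cost of the marks}\label{s:cost}

Fix $\ell\geq1$ and let $N$ be large. For an edge $a$ of $\T$, let $\Lambda_a$ be the cube of radius $\ell$ about $a^-$. Distances between edges are measured between their tails. A mark is \textbf{isolated} if there is no other mark within distance $10\ell$. An \textbf{exit trail} of an isolated mark $a$ is a trail that starts with $a$ and stops on first reaching a vertex outside $\Lambda_a$. An \textbf{$\ell$-contraction} is a connected digraph obtained from $\T$ by contracting exit trails of some of the isolated marks.

\begin{lemma}\label{lem:green}
If $H$ is an $\ell$-contraction with marks $A$, then for all vertices $x,y$ of $H$,
\[
|G_{H,A}(x,y)-g(x-y)|\leq C_\ell\bigl((1+\dist(x,A))^{2-d}+|A|^{2/d-1}\bigr).
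\]
\end{lemma}

\begin{proof}
Let $u=G_{H,A}(\cdot,y)$, extended by zero to deleted vertices, and let $z_a$ be the head of the mark $a$ in $H$. Summing $\mathcal Lu=\delta_y$ over all vertices gives $\sum_au(z_a)=1$. Since $u\geq0$ and $\mathcal Lu\geq0$, we have $u(e^+)\leq2d\,u(e^-)$ for each unmarked edge $e$.

Suppose that the exit trail of $a$ has been contracted. Then $z_a$ lies on the sphere of radius $\ell+1$ about $a^-$. This sphere is connected, and its edges are present and unmarked. No marked edge has its head in $\Lambda_a$. Following an Eulerian circuit of $H$ backwards, we see that each vertex of $H$ in $\Lambda_a$ can be reached from the sphere by an unmarked trail within $\Lambda_a$. Thus $u\leq C_\ell u(z_a)$ on the exit trail.

Comparing $\Delta$ with $\mathcal L$, it follows that $\Delta u=\delta_y-\sum_aq_a$, where $q_a$ is supported within distance $\ell+1$ of $a^-$ and $\|q_a\|_1\leq C_\ell u(z_a)$. (For an uncontracted mark, $q_a=u(z_a)\delta_{a^-}$.) Writing $\bar u$ for the average of $u$ over $\T$, we obtain
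\[
u=\bar u+g(\cdot-y)-\sum_ag*q_a,\qquad\sum_a\|q_a\|_1\leq C_\ell.
\]
By \eqref{eq:g}, the convolutions contribute at most $C_\ell(1+\dist(x,A))^{2-d}$ at $x$. To bound $\bar u$, average the identity over the points $z_a$. The left side averages to $1/|A|$. Each vertex occurs at most $2d$ times among the $z_a$, so \eqref{eq:g} bounds the average of $|g(z_a-v)|$ by $C|A|^{2/d-1}$ for every $v$. Hence $\bar u\leq C_\ell|A|^{2/d-1}$.
\end{proof}

For an unmarked edge $e$ of $H$, let $p(e)$ be the number of routings in $\Omega(H,A\cup\{e\})$ in which the cycle of $e$ avoids $A$, divided by $|\Omega(H,A)|$. Define $p_\ell(e)$ in the same way, with the further requirement that this cycle leaves $\Lambda_e$.

\begin{lemma}\label{lem:loops}
For every $\ell$-contraction we have $p(e)\leq C_\ell$. For every $\varepsilon>0$ there are $\ell$ and $L>10\ell$ such that $p_\ell(e)\leq\varepsilon$ for every $\ell$-contraction in which $N$, $|A|$ and $\dist(e,A)$ are all at least $L$.
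\end{lemma}

\begin{proof}
Write $x=e^-$. Marking $e$ adds $1$ to the $(x,e^+)$ entry of $\mathcal L$. By \eqref{eq:det} we have $p(e)=G(e^+,x)$, which is at most $C_\ell$ by Lemma~\ref{lem:green}.

Take a routing counted by $p_\ell(e)$, and order $A\cup\{e\}$ with $e$ last. The cycle of $e$ is then the last piece. Start from the last vertex outside $\Lambda_e$ that it visits, and follow the last entries of the stacks. This leads to $x$ within $\Lambda_e$, and $\rho_x=e$. By Theorem~\ref{thm:BEST}, $p_\ell(e)\det\mathcal L$ is therefore at most the number of forests of $(H,A)$ with an additional root at $x$ in which the tree of $x$ leaves $\Lambda_e$.

This event is determined by the choices of $\rho$ within distance $\ell+1$ of $x$. The number of forests with given such choices is the determinant of $\mathcal L$ with the corresponding rows replaced. By \eqref{eq:det}, our bound on $p_\ell(e)$ is a fixed polynomial in the entries $G(y,z)$ with $y,z$ within distance $\ell+2$ of $x$. As $L\to\infty$ these entries converge uniformly to $g_\infty(y-z)$, by Lemma~\ref{lem:green}. The Green functions of large wired boxes have the same limit. The polynomial therefore converges to $g_\infty(0)$ times the probability that the component of the origin in Theorem~\ref{thm:LMS} leaves $[-\ell,\ell]^d$. This tends to zero as $\ell\to\infty$.
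\end{proof}

Let $Z$ be the number of Eulerian circuits of $\T$. Let $Z(A)$ be the number of routings in $\Omega(\T,A)$ in which the cycle of each isolated mark $a$ leaves $\Lambda_a$. Let $\kappa(A)$ be the number of marks that have another mark within distance $L$. The next estimate drives both of our theorems.

\begin{proposition}\label{prop:cost}
Given $\varepsilon>0$, choose $\ell$ and $L$ as in Lemma~\ref{lem:loops}. For all large $N$ and all nonempty $A$,
\[
Z(A)\leq Z\exp\bigl(\varepsilon|A|+C_\varepsilon(1+\kappa(A))\bigr).
\]
\end{proposition}

\begin{proof}
List the marks as $a_1,a_2,\ldots$, and let $A_i=\{a_1,\ldots,a_i\}$. Define $Z_i$ like $Z(A_i)$, but with isolation always understood relative to $A$. Then $Z_1=Z$.

Partition the routings counted by $Z_{i+1}$ according to the exit trails of the isolated marks in $A_i$, and let $H$ be the corresponding contraction. It is connected, since the complement of the cubes of these marks is connected and every cycle visits it. The routings with these trails that belong to $\Omega(\T,A_i)$ number at most $|\Omega(H,A_i)|$, and the sum of $|\Omega(H,A_i)|$ over $H$ is at most $Z_i$. In the remaining routings, the cycle of $a_{i+1}$ avoids $A_i$, and it leaves $\Lambda_{a_{i+1}}$ if $a_{i+1}$ is isolated. By Lemma~\ref{lem:loops}, we always have $Z_{i+1}\leq(1+C_\ell)Z_i$, and we have $Z_{i+1}\leq(1+\varepsilon)Z_i$ if $i\geq L$ and $a_{i+1}$ is not counted by $\kappa(A)$.
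\end{proof}

\subsection{There are no intermediate excursions}\label{s:medium}

Let $\tau(e)$ be the least $n\geq1$ with $(\sigma^ne)^-=e^-$. By symmetry, its law does not depend on $e$.

\begin{proposition}\label{prop:medium}
For each $\delta>0$ there are $K<\infty$ and $\beta>0$ such that $\P(K<\tau(e)\leq\beta m)\leq\delta$ for all large $N$.
\end{proposition}

\begin{proof}
Fix $\varepsilon>0$, take $\ell$ and $L$ from Lemma~\ref{lem:loops}, and let $K=2d(2\ell+1)^d$. A trail with more than $K$ edges cannot stay in a cube of radius $\ell$. Call $e$ \emph{intermediate} if $K<\tau(e)\leq\beta m$, and let $\alpha_N$ be the probability of this event.

Let $A$ consist of independent uniform edges $a_1,\ldots,a_M$, and let $J$ be the set of $i\geq2$ such that $a_i$ is intermediate. Let $\mathcal G$ be the event that the $a_i$ are more than $L$ apart in space and more than $\beta m+1$ apart along the circuit. Then $\P(\mathcal G^c)\leq CM^2\beta+o(1)$ as $N\to\infty$.

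Suppose that $\mathcal G$ holds and $M\beta<1/2$. For $I\subseteq J$, split off the excursion starting with $a_i$ as a separate cycle for each $i\in I$. These excursions are disjoint, and the resulting routing is counted by $Z(A)$. It determines $I$, as the set of indices of the marks that are not on the cycle of $a_1$. It also determines $\sigma$ up to $(2d)^{|I|}$ choices. Summing over $I$ with weight $(2d)^{-|I|}$ and using Proposition~\ref{prop:cost}, we get
\[
\E\bigl[\one_{\mathcal G}(1+1/2d)^{|J|}\bigr]\leq e^{\varepsilon M+C_\varepsilon}.
\]
On the other hand, conditioning on $\sigma$ and applying Jensen's inequality gives $\E(1+1/2d)^{|J|}\geq(1+\alpha_N/2d)^{M-1}$. Therefore
\[
(1+\alpha_N/2d)^{M-1}\leq e^{\varepsilon M+C_\varepsilon}+2^M\bigl(CM^2\beta+o(1)\bigr).
\]
Taking $M$ large and then $\beta$ small gives $\limsup_N\alpha_N\leq2d(e^{2\varepsilon}-1)$.
\end{proof}

\subsection{Local averages}\label{s:avg}

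We attach two quantities to each edge. The \textbf{position} $U(e)\in\R/\Z$ is defined by $U(\sigma e)=U(e)+1/m$, with the position of one edge chosen uniformly and independently of $\sigma$. For the second, let $R\to\infty$ with $R\leq N$, fix $\alpha>0$, and set $\lambda=\alpha/R^2$ and $\mu=2d\lambda/(1-\lambda)$. Let $\theta\in(2\pi/N)\Z^d$ satisfy $|\theta|=O(1/R)$. Writing $X_k(e)=(\sigma^ke)^-$, put
\begin{equation}\label{eq:Y}
Y(e)=\sum_{k\geq0}\lambda(1-\lambda)^ke^{i\theta\cdot(X_{-k}(e)-X_0(e))}-\frac{\mu}{\mu+\omega(\theta)}.
\end{equation}
Let $\langle\cdot\rangle_K$ denote the average over the edges with tail in $[-K,K]^d$.

\begin{proposition}\label{prop:avg}
Let $I$ be the arc of $\R/\Z$ running from one independent uniform point to another. Then
\[
\limsup_{N\to\infty}\E\bigl|\langle\one(U\in I)\rangle_K-|I|\bigr|\leq CK^{1-d/2}
\quad\text{and}\quad
\limsup_{N\to\infty}\E|\langle Y\rangle_K|\leq CK^{1-d/2}.
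\]
\end{proposition}

\begin{proof}
For a colouring $\chi$ of the edges of $\T$, define $n$ and $\eta$ as in Section~\ref{s:conc}. Put $D\eta(x)=\sum_{e^+=x}\eta(e)-\sum_{e^-=x}\eta(e)$, so that $DD^*=2\Delta$. Since $\eta$ sums to zero over the edges leaving each vertex, we have
\begin{equation}\label{eq:fick}
\Delta n=s+D\eta,\qquad\text{where}\quad s(x)=\sum_{e^-=x}\bigl(\chi(e)-\chi(\sigma^{-1}e)\bigr).
\end{equation}
Let $P_K$ be averaging over cubes of radius $K$. Let $\mathcal R_\mu=(\Delta+\mu)^{-1}$, and let $\mathcal R_0$ be convolution with $g$. The nonzero eigenvalues of $Q=D^*\mathcal R_\mu P_K^2\mathcal R_\mu D$ are those of $2P_K^2\Delta\mathcal R_\mu^2$. Hence $\|Q\|\leq C/(\mu+N^{-2})$, and $\tr Q\leq2\tr(P_K^2\mathcal R_0)\leq CN^dK^{2-d}$ by \eqref{eq:g}. Whenever Lemma~\ref{lem:conc} applies with $\Gamma=C$, it therefore gives
\begin{equation}\label{eq:Q}
\E_\nu\|P_K\mathcal R_\mu D\eta^W\|_2^2\leq C\Bigl(N^dK^{2-d}+\frac{\cH}{\mu+N^{-2}}\Bigr),
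\end{equation}
and the same holds with $\mu=0$. By translation invariance it suffices to prove both estimates after averaging over the centre of the cube.

\medskip
\noindent\emph{Positions.} The edges with $U\in I$ form the part of the circuit running from $a$ up to but not including $b$, where $a$ and $b$ are independent uniform edges that are independent of $\sigma$. We may assume that $a\neq b$. Take $H=\T$, $A=\{a,b\}$, $h(a)=1$ and $h(b)=0$, and let $W=\T\setminus\{a^-,b^-\}$. Lemmas~\ref{lem:green} and~\ref{lem:loops} with $\ell=1$ give $\Gamma\leq C$ and $\cH=\log(|\Omega(\T,A)|/Z)\leq C$. The average $\bar n$ of $n$ is $|I|+O(1/m)$, and $n-\bar n=\mathcal R_0(s+D\eta)$ by \eqref{eq:fick}. The function $s+D(\eta-\eta^W)$ has bounded $\ell^1$ norm, so its contribution has $\ell^2$ norm $O(\|g\|_2)=o(N^{d/2})$. The first estimate now follows from \eqref{eq:Q}, as $N^2=o(N^d)$.

\medskip
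\noindent\emph{Displacements.} Mark each edge independently with probability $\lambda$, and note that $\lambda m\geq c_\alpha N$. Let $h(x)=e^{i\theta\cdot x}$, and colour the piece of $a$ by $h(a^-)$. (Put $\chi=0$ if there are no marks.) Define
\[
\zeta(e)=(\one_{e\in A}-\lambda)\bigl(h(e^-)-\chi(\sigma^{-1}e)\bigr),\qquad\zeta(x)=\sum_{e^-=x}\zeta(e).
\]
Only marked edges contribute to $s$, and $\sum_{e^-=x}\chi(\sigma^{-1}e)=2d\,n(x)-s(x)$. Hence $s=\lambda(2dh-2dn+s)+\zeta$, and \eqref{eq:fick} becomes
\begin{equation}\label{eq:resolvent}
n-\frac{\mu}{\mu+\omega(\theta)}h=\frac{\mathcal R_\mu\zeta}{1-\lambda}+\mathcal R_\mu D\eta.
\end{equation}

We first treat $\zeta$. Given $\sigma$ and edges $e\neq f$, one of the two arcs between them has at least $m/2-1$ edges. Say it runs from $f$ to $e$. It contains a mark except with exponentially small probability in $N$, and in that case neither $\zeta(e)$ nor $\chi(\sigma^{-1}f)$ depends on whether $f$ is marked. So $\E\zeta(e)\overline{\zeta(f)}$ is exponentially small, while $\E|\zeta(e)|^2\leq4\lambda$. Using $\lambda(\omega+\mu)^{-2}\leq C\lambda^{1/4}\omega^{-5/4}$ for the nonzero modes and $d\geq3$, we get
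\[
N^{-d}\E\|\mathcal R_\mu\zeta\|_2^2\leq C\lambda N^{-d}\tr\mathcal R_\mu^2+o(1)\leq C\Bigl(\frac1{\lambda N^d}+\lambda^{1/4}\Bigr)+o(1)\to0.
\]

To treat $\eta$, fix $\varepsilon>0$ and take $\ell$ from Proposition~\ref{prop:cost}. Condition on $A$ and on the exit trails of the isolated marks, and let $H$ be the contraction. The conditional law of $\sigma$ is uniform on the $Z_H$ Eulerian circuits of $H$, so that $\cH=\log(|\Omega(H,A)|/Z_H)$. By Jensen's inequality,
\[
\E[\cH\mid A]\leq\log\sum_H\frac{|\Omega(H,A)|}{Z}\leq\log\frac{Z(A)}Z.
\]
Since $\E\kappa(A)\leq C_\varepsilon\lambda^2m$, Proposition~\ref{prop:cost} yields $\E\cH\leq(\varepsilon+o(1))\lambda m$.

Let $W$ be the set of vertices at distance more than $L'$ from $A$. By Lemma~\ref{lem:green}, we can choose $L'=L'(\varepsilon)>\ell+1$ so that $G(x,x)\leq g(0)+1$ on $W$ whenever $|A|\geq L'$. This bound does not depend on $\varepsilon$. The event $|A|<L'$ has vanishing probability, and we may discard it because the left side of \eqref{eq:resolvent} is bounded. Off this event, \eqref{eq:Q} bounds the expectation of $N^{-d}\|P_K\mathcal R_\mu D\eta^W\|_2^2$ by $C(K^{2-d}+\varepsilon)+o(1)$.

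Finally, $\|\eta-\eta^W\|_1\leq C_\varepsilon|A|$. The gradient of the heat kernel at time $t$ has $\ell^1$ norm at most $Ct^{-1/2}$, so $\mathcal R_\mu D$ has norm at most $C\mu^{-1/2}$ on $\ell^1$. Thus $N^{-d}\E\|\mathcal R_\mu D(\eta-\eta^W)\|_1\leq C_\varepsilon\lambda^{1/2}\to0$.

Altogether, $P_K$ applied to the left side of \eqref{eq:resolvent} has expected modulus at most $C(K^{2-d}+\varepsilon)^{1/2}+o(1)$, on average over $\T$. Now
\[
\E[\chi(e)\mid\sigma]=h(e^-)\Bigl(Y(e)+\frac{\mu}{\mu+\omega(\theta)}\Bigr)+o(1),
\]
and $h$ varies by $o(1)$ on a cube of radius $K$. Averaging over the marks and letting $\varepsilon\to0$ proves the second estimate.
\end{proof}

\subsection{The strands of the local limit}\label{s:strands}

The quantity $Y(e)$ depends essentially on the past of $e$. We also fix a function of the future,
\begin{equation}\label{eq:F}
F(e)=\exp\Bigl(i\sum_{j=1}^k\theta_j\cdot(X_{n_j}(e)-X_0(e))\Bigr),
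\end{equation}
where $k$ is fixed, $0\leq n_j=O(R^2)$, and $\theta_j\in(2\pi/N)\Z^d$ satisfy $|\theta_j|=O(1/R)$. Call $\Phi(e)=(U(e),Y(e),F(e))$ the \textbf{label} of $e$.

By compactness, along a subsequence, the routing, the labels, and the cyclic order in which the circuit visits triples of edges converge jointly in law to a translation-invariant configuration on $\Z^d$. In this section we work with such a limit. Its routing $\sigma$ has only bi-infinite orbits, which we call \textbf{strands}. Two distinct strands \textbf{touch} if they visit a common vertex. Any two strands are joined by a chain of touching strands.

Let $\cI$ be the $\sigma$-algebra of translation-invariant events. Let $\fm$ be the conditional law of $\Phi(e_0)$ given $\cI$, where $e_0$ is a uniform edge leaving $0$. By the ergodic theorem, $\fm$ is the limiting empirical distribution of the labels in large cubes. Almost surely:
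\begin{enumerate}
\item[(P1)] Labels are constant along strands, since $\Phi(\sigma e)-\Phi(e)=o(1)$ on $\T$.
\item[(P2)] Edges with the same tail and the same position lie on the same strand, by Proposition~\ref{prop:medium}.
\item[(P3)] Under $\fm$, the position $U$ is uniform and $Y$ has mean zero, by Proposition~\ref{prop:avg}. In particular, the edges with any given position have density zero, and there are infinitely many strands.
\end{enumerate}

Since $\sigma$ is a bijection, moving the root from $e_0$ to $\sigma e_0$ and translating is an invertible measure-preserving map. We call it the \textbf{shift}. By the ergodic theorem, averages along a strand exist almost surely and \emph{agree in the two directions}.

\medskip
\noindent\textbf{Switches.} Let $\{e_1,e_2\}$ and $\{e_3,e_4\}$ be chords at different vertices. They are \textbf{interlaced} if they alternate in the cyclic order. In that case they cut a circuit of $\T$ into four arcs, each beginning with one of the $e_j$. The \textbf{switch} replaces $\sigma$ by $\sigma'=(e_1\,e_2)(e_3\,e_4)\circ\sigma$. This reassembles the arcs, in the opposite cyclic order, into a circuit in which the chords are again interlaced. We keep $U(e_1)$ fixed, so that the positions in each arc are rotated by a common amount. The switch is a measure-preserving involution of the event that the chords are interlaced. It acts continuously on the routing, order and positions, so it remains measure-preserving for these data in the limit. There are only countably many switches, and so almost sure properties also hold after any switch.

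\begin{lemma}\label{lem:repair}
Almost surely, for every finite $\Theta\subset\R/\Z$ there is a cube whose outgoing edges have positions that avoid $\Theta$ and meet every component of its complement. Consequently, every chord with two distinct positions is interlaced with a chord whose positions are distinct and avoid any given finite set.
\end{lemma}

\begin{proof}
Here the outgoing edges of a cube are those with tail in it. Fix finitely many arcs with rational endpoints. By (P3) and the ergodic theorem, the density of the cubes of radius $K$ whose positions meet all these arcs tends to $1$ as $K\to\infty$. For fixed $K$, the cubes whose positions meet $\Theta$ have density zero. This proves the first claim.

For the second, include the two positions of the chord in $\Theta$. Divide the outgoing edges of the cube into two classes, according to the side of the chord on which their positions lie. The edges $e$ and $\sigma e$ have the same class and the cube is connected. So some vertex has outgoing edges of both classes.
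\end{proof}

\begin{lemma}\label{lem:distinct}
Almost surely, distinct strands have distinct positions.
\end{lemma}

\begin{proof}
Otherwise, let $r$ be the least graph distance at which, with positive probability, the tails of two edges $e,f$ on distinct strands with $U(e)=U(f)$ can lie. By (P2), $r\geq1$. Exchanging their names if necessary, assume that $e$ comes just before $f$, meaning that $(e',e,f)$ is in cyclic order whenever $U(e')\neq U(f)$.

Let $f'$ be an edge leaving $f^-$ whose head is at graph distance $r-1$ from $e^-$. If $U(f')=U(f)$, then $\sigma f'$ is on the strand of $f$ by (P2), contradicting minimality. Otherwise, use Lemma~\ref{lem:repair} to switch $\{f,f'\}$ with a chord having two new positions. The edges $e$ and $\sigma^{-1}f$ lie in the same arc, so they still have the same position after the switch. The second is now followed by $f'$. The strand of $e$ contains none of the four switched edges, so it is unchanged. Thus $e$ and $\sigma'f'$ have the same position and lie on distinct strands, which again contradicts minimality.
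\end{proof}

From now on we only switch edges lying on four distinct strands. On $\T$ the four arcs then have lengths of order $m$. Up to an error $o(1)$, the values $Y(e)$ and $F(e)$ depend only on the $o(m)$ steps before and after $e$ respectively. Taking a joint limit of the configuration and its image, we see that the switch is measure-preserving for the full labels, with the following action. The four strands are cut, and each new strand inherits $Y$ from its past half and $F$ from its future half. The uncut strands keep their values of $Y$ and $F$. Their positions are moved by a common interval exchange $T$ of the circle.

In particular, if $s$ and $t$ touch, Lemma~\ref{lem:repair} supplies a switch that joins the past of $s$ to the future of $t$, and the past of $t$ to the future of $s$. It leaves any prescribed third strand uncut.

For distinct strands $s,t$ and fixed $r\geq0$, let $a(s,t)$ be the density of the times at which $s$ is within distance $r$ of $t$. These densities exist for all pairs simultaneously and agree in the two directions. To see this, average along $s$ the counting measure on the positions of the other strands within distance $r$. The limit is a finite shift-invariant measure. The ergodic theorem applies to each of its atoms, and weak convergence shows that all other positions occur with density zero. In particular $\sum_ta(s,t)\leq C_r$.

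We will also use that the times at which the past half of a strand is within distance $r$ of its future half have density zero, and vice versa. Indeed, the largest time lag at which a strand comes within distance $r$ of its current location is finite, and it is stationary under the shift.

\begin{lemma}\label{lem:contact}
Almost surely, $a(s,t)=0$ for all $r$ and all distinct strands $s,t$.
\end{lemma}

\begin{proof}
Let $s$ and $s'$ touch, and switch them. Let $p$ consist of the past of $s$ and the future of $s'$, and let $q$ consist of the other two halves. If the strand $t$ is left uncut, then computing $a(p,t)$ in the two directions gives
\begin{equation}\label{eq:a1}
a(s,t)=a(s',t)\qquad(t\neq s,s').
\end{equation}
The past of $s$ is near the future of $s$ with density zero. It is also near the future of $s'$ with density zero, since these are the two halves of $p$. Thus $a(p,q)$ computed backwards equals $a(s,s')$. In the same way, computed forwards it equals $a(s',s)$. Hence
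\begin{equation}\label{eq:a2}
a(s,s')=a(s',s).
\end{equation}

Suppose that $a(s,t)=a>0$. By applying \eqref{eq:a1} along a chain from $s$ to $t$, we may assume that $s$ touches $t$. Then $a(t,s)=a$ by \eqref{eq:a2}. Any other strand $s'$ is joined to $\{s,t\}$ by a shortest chain, so \eqref{eq:a1} gives $a(s',t)=a$ or $a(s',s)=a$.

Fix a rational $a'\in(0,a)$. Call an edge $e$ on a strand $s'$ \emph{$n$-good} if, for each of the finitely many $t'$ with $a(s',t')>a'$, at least $a'n$ of the edges $e,\ldots,\sigma^{n-1}e$ are within distance $r$ of $t'$. Every edge is $n$-good for all large $n$. By the ergodic theorem on $\Z^d$, the $n$-good edges have positive density for some $n$. Each $\sigma^j$ is a bijection with bounded displacement, so the edges within distance $r$ of $s\cup t$ have positive density. This contradicts (P3).
\end{proof}

\begin{proposition}\label{prop:iid}
Conditionally on $\cI$ and $\sigma$, the labels of distinct strands are independent with law $\fm$.
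\end{proposition}

\begin{proof}
Fix edges $f_1,\ldots,f_k$. Let $\cD$ be the intersection of the event that they lie on distinct strands with an event depending on $\sigma$ in a finite set. For an edge $e$ that is a translate of $f_1$, translate the configuration so that $e$ moves to $f_1$. If $\cD$ then holds, let $M(e)$ be the unit mass at $(\Phi(f_2),\ldots,\Phi(f_k))$. In all other cases let $M(e)=0$. Let $\bar M(s)$ be the average of $M$ along the strand $s$, in the sense of weak convergence. An atom in one of its position marginals would give another strand near $s$ at a positive density of times. By Lemma~\ref{lem:contact}, there are no such atoms.

Let $s$ and $t$ touch, and switch them to join the past of $s$ to the future of $t$ in a strand $p$. By Lemma~\ref{lem:contact} and the remark before it, for all but a density zero set of edges $e$ in the past of $s$, the neighbourhood relevant to $M(e)$ meets the four cut strands only in the past of $s$. For these edges, and away from the two switched vertices, the switch changes $M(e)$ only by applying $T$ to the positions. The same holds along the future of $t$. The map $T$ has finitely many discontinuities, and these carry no mass. Hence
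\[
T_*\bar M(s)=\bar M(p)=T_*\bar M(t).
\]
Since $T$ is invertible, $\bar M(s)=\bar M(t)$. Thus $\bar M$ is the same for all strands, and it is $\cI$-measurable.

Both $\Phi(e_0)$ and all $\cI$-measurable variables are invariant under the shift. For bounded continuous $\psi$, the ergodic theorem therefore gives $\E[\psi(\Phi(e_0))M(e_0)\mid\cI]=\fm(\psi)\bar M$. Comparing with the case $\psi=1$ shows that, given $\cI$ and $\cD$, the label $\Phi(f_1)$ has law $\fm$ and is independent of the other $k-1$ labels. The same applies to each $f_j$, and the proposition follows.
\end{proof}

It remains to decouple the two halves of a single strand.

\begin{proposition}\label{prop:markov}
Almost surely, $\fm(YF)=0$. Consequently $\E[Y(e_0)F(e_0)]\to0$ on $\T$ as $N\to\infty$.
\end{proposition}

\begin{proof}
Fix chords $\{e_1,e_2\}$ and $\{e_3,e_4\}$ at different vertices. Let $\cD$ be the event that these edges lie on four distinct strands, and let $\mathcal J\subseteq\cD$ be the event that the chords are also interlaced. Let $x$ and $x'$ be the circular distances between the two positions of the first and the second chord respectively, and put $\psi(x)=1/(x(1-x))$. The switch exchanges $x$ and $x'$, exchanges $Y(e_1)$ and $Y(e_2)$, and fixes $F(e_2)$. It also fixes the spatial average $\Xi=\overline{\fm(YF)}$, since the cut strands have density zero. Hence
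\[
\E\bigl[\Xi\,\one_{\mathcal J}\,\psi(x)\,Y(e_1)F(e_2)\bigr]=\E\bigl[\Xi\,\one_{\mathcal J}\,\psi(x')\,Y(e_2)F(e_2)\bigr].
\]
We evaluate both sides using Proposition~\ref{prop:iid}. Given the positions of one chord, at distance $x$, two independent uniform positions are interlaced with them with probability $2x(1-x)$. In particular, both integrands are integrable. On the left, integrating out $U(e_3)$ and $U(e_4)$ gives $2\E[\Xi\,\one_\cD\,\fm(Y)\fm(F)]$, which is zero by (P3). On the right, rotation invariance shows that the integral of $\one_{\mathcal J}\psi(x')$ over $U(e_1),U(e_3),U(e_4)$ does not depend on $U(e_2)$, so it equals $2$. The right side is therefore $2\E[\one_\cD|\fm(YF)|^2]$.

Thus $\fm(YF)=0$ almost surely on $\cD$. By Lemma~\ref{lem:repair}, $\cD$ almost surely holds for some pair of chords. The last assertion follows because the subsequence was arbitrary.
\end{proof}

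\subsection{Proof of the main theorems}\label{s:main}

\begin{proof}[Proof of Theorem~\ref{thm:BM}]
Let $R\to\infty$ with $R\leq N$. Let $\theta\in(2\pi/N)\Z^d$ satisfy $R\theta\to\xi$, let $F$ be as in \eqref{eq:F}, and put
\[
f_N(t)=\E\bigl[e^{i\theta\cdot(X_{-\lfloor tR^2\rfloor}-X_0)}F(e_0)\bigr].
\]
We have $\mu/(\mu+\omega(\theta))\to\alpha/(\alpha+|\xi|^2/2d)$. By \eqref{eq:Y} and Proposition~\ref{prop:markov}, for every $\alpha>0$,
\begin{equation}\label{eq:laplace}
\int_0^\infty\alpha e^{-\alpha t}f_N(t)\,dt-\frac{\alpha}{\alpha+|\xi|^2/2d}\,\E F(e_0)\to0.
\end{equation}

We next check equicontinuity. The increments of $X$ are stationary, so $v(n)=\|1-e^{i\theta\cdot X_n}\|_{L^2}$ satisfies $v(n)\leq v(n+k)+v(k)$. Let $\gamma$ be geometric on $\{0,1,\ldots\}$ with parameter $\lambda=\alpha/R^2$. Taking $F=1$ in \eqref{eq:laplace} gives $\E v(\gamma)^2\leq|\xi|^2/(d\alpha)+o(1)$. Uniformly in $n\leq R^2/\alpha$, we deduce that
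\[
v(n)\leq\E v(n+\gamma)+\E v(\gamma)\leq\bigl(1+(1-\lambda)^{-n}\bigr)\E v(\gamma)\leq C|\xi|\alpha^{-1/2}+o(1).
\]
Since $\alpha$ is arbitrary, the functions $f_N$ are asymptotically equicontinuous. By \eqref{eq:laplace} and uniqueness of Laplace transforms,
\[
f_N(t)-e^{-t|\xi|^2/2d}\,\E F(e_0)\to0\qquad\text{for every }t\geq0.
\]
Now use stationarity of the increments and induction on $k$, taking for $F$ the factors that belong to the later increments. Whenever $0=t_0<\cdots<t_k$ and the frequencies $\theta_j\in(2\pi/N)\Z^d$ satisfy $R\theta_j\to\xi_j$, we obtain
\[
\E\exp\Bigl(i\sum_j\theta_j\cdot(X_{\lfloor t_jR^2\rfloor}-X_{\lfloor t_{j-1}R^2\rfloor})\Bigr)\to\exp\Bigl(-\sum_j\frac{(t_j-t_{j-1})|\xi_j|^2}{2d}\Bigr).
\]
For $R=N$ this is the first statement of the theorem. If $R/N\to0$, the convergence is locally uniform in the rescaled frequencies, since it holds along every sequence of them. Expanding a smooth compactly supported test function in a Fourier series of period $N/R$ gives the second statement.
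\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:infinite}]
The local limit exists by Lemma~\ref{lem:local}. Given $R_j\to\infty$, choose $N_j\geq R_j^4$ so large that the laws of the first $\lceil R_j^3\rceil$ steps of $X$ and of $X^\infty$ are within $1/j$ in total variation. Then apply Theorem~\ref{thm:BM}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:aldous}]
The vector $(L_i)$ converges in law by Lemma~\ref{lem:local}. Take any subsequential limit as in Section~\ref{s:strands}. An excursion is infinite precisely when it starts at the last visit of its strand to the origin, so $S$ is the number of strands through the origin. By (P2), the corresponding $L_i/m$ converges to the gap from the position of this strand to the next position of a strand through the origin, or to $1$ if $S=1$. By Proposition~\ref{prop:iid} and (P3), these $S$ positions are independent and uniform given $\sigma$. Their gaps are thus uniform on the simplex. This identifies the limit, and it remains to show that $\P(S=k)>0$ for $1\leq k\leq2d$.

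We first modify the limiting routing locally. Choose a cube $Q_0\ni0$ that meets at least $2d$ strands. Choose a cube $Q\supseteq Q_0$ within which each vertex of $Q_0\setminus\{0\}$ is joined to $0$ by $2d$ edge-disjoint paths. Form a digraph on $Q\cup\{\partial\}$ by keeping the edges within $Q$ and replacing the segments of strands that run outside $Q$ as follows. A finite segment becomes a single edge, and a half-infinite segment becomes an edge from or to $\partial$. In-degrees equal out-degrees in this digraph. Every set that contains $0$ but not $\partial$ is entered by at least $2d$ edges: use the strands if the set contains $Q_0$, and the paths if it does not.

Set aside $2d-k$ closed trails of length two at $0$. By Menger's theorem, the remaining edges contain $k$ edge-disjoint paths from $\partial$ to $0$. By counting degrees, what is left decomposes into $k$ trails from $0$ to $\partial$, some trails from $\partial$ to $\partial$, and some closed trails in $Q\setminus\{0\}$. As $Q\setminus\{0\}$ is connected, the last of these can be spliced one by one into the other trails at vertices other than $0$. At $0$, join the incoming and outgoing trails in pairs, and insert the $2d-k$ closed excursions into one of the pairs. The resulting routing agrees with $\sigma$ outside $Q$, has no finite cycle, and has exactly $k$ infinite excursions.

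By Lemma~\ref{lem:repair}, there is a cube $Q'$ that avoids the strands meeting $Q$ and contains a position in each gap between their positions. There are only countably many choices of $Q$, $Q'$, the finite segments and the modification, so one choice works with positive probability. With probability bounded away from zero along our subsequence, the same modification can therefore be made to the circuit of $\T$, and it gives a routing with the following properties. Every cycle visits $Q'$. There are $2d-k$ excursions of bounded length, which avoid $Q'$. The other $k$ excursions take a diverging time to reach $Q'$ or to return to $0$.

As long as there is more than one cycle, two cycles share a vertex of $Q'$, and we merge them there. We end with an Eulerian circuit having $2d-k$ bounded excursions and $k$ excursions of diverging length. It differs from $\sigma$ only in $Q\cup Q'$, so it arises from boundedly many circuits $\sigma$. Hence $\P(S=k)>0$.
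\end{proof}

\begin{remark}
Proposition~\ref{prop:iid} also gives a description of the limits left aside in \cite{HH}. For $d\geq3$, every local limit of the uniform Eulerian circuit of the torus consists of infinitely many bi-infinite paths of density zero, and the circuit traverses these paths at independent uniform times.
\end{remark}

\end{document}
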